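\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{main}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{Spin glass order on long-range percolation graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the diluted power-law Ising spin glass on $\Z^d$. Two sites
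at distance $r$ interact with probability of order $r^{-\rho}$, where
$d<\rho<2d$, and the strength of a bond does not depend on its length.
For every symmetric coupling law with a bounded density, we prove that
there is spin glass order at some positive temperature if and only if
the interaction graph percolates. As the temperature tends to zero, the
mean squared overlap tends to the square of the percolation probability.
For arbitrary symmetric couplings, including $\pm1$ couplings, we obtain
an ordered phase for every $d<\rho<2d$ when the mean degree is large.
For $\pm1$ couplings and any mean degree above $2$, we obtain order at
all low temperatures when $\rho$ is close to $d$.

The main estimate says that a large number of small random signs makes
the overlap of two replicas almost nonnegative, whatever the underlying
measure. We apply it to weak effective bonds, which are carried by rare
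chains of frustrated triangles in the graph.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setup of the problem}

Let $d\ge1$, $d<\rho<2d$ and $\lambda>0$. Distinct sites $x,y\in\Z^d$
are joined by an edge, independently, with probability $p(x-y)$, where
\begin{equation}\label{kernel}
p(x)=1-\exp(-\lambda|x|^{-\rho})\quad(x\neq0),\qquad p(0)=0.
\end{equation}
The mean degree $z=\sum_xp(x)$ is finite. Let $\theta$ be the probability
that the origin lies in an infinite cluster. The edges carry independent
couplings $J_{xy}$ with a common symmetric law $\nu\ne\delta_0$. On
$\Lambda_N=\{1,\dots,N\}^d$, the Gibbs measure at inverse temperature
$\beta>0$ is proportional to
\[
\exp\Big(\beta\sum_{\text{edges }\{x,y\}\subset\Lambda_N}
J_{xy}\sigma_x\sigma_y\Big),\qquad \sigma\in\{-1,1\}^{\Lambda_N}.
\]
We write $\av{\cdot}$ for the average over independent samples
$\sigma^1,\sigma^2$ of this measure, called \emph{replicas}, and $\E$ for
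the average over the graph and the couplings. The \emph{overlap} on
$A\subset\Lambda_N$ is $R_A=|A|^{-1}\sum_{x\in A}\sigma^1_x\sigma^2_x$.
Put
\[
q(\beta)=\liminf_{N\to\infty}\E\av{R_{\Lambda_N}^2}
=\liminf_{N\to\infty}\frac1{|\Lambda_N|^2}
\sum_{x,y\in\Lambda_N}\E\av{\sigma_x\sigma_y}^2,
\]
and let $\bar q(\beta)$ be the corresponding upper limit. There is
\emph{spin glass order} if $q(\beta)>0$. In that case the spin flip
symmetry is broken in infinite volume; see Proposition \ref{gibbs}. At
high temperature there is no order. Indeed, the usual comparison of the
Fortuin--Kasteleyn representation with independent percolation \cite{N}
gives $\bar q(\beta)=0$ when $z\,\E(1-e^{-2\beta|J|})<1$.

In dimension one, models of this kind are known as spin glasses on
L\'evy lattices. They were introduced, on a ring and with $\pm1$
couplings, by Leuzzi, Parisi, Ricci-Tersenghi and Ruiz-Lorenzo
\cite{LPRR}, who predicted a spin glass phase for $1<\rho<2$. The
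version with Gaussian couplings was studied in \cite{KLY}. These models
are standard numerical substitutes for the Edwards--Anderson model, with
$\rho$ playing the role of the dimension. The problem that we address is
the existence of their ordered phase.

For continuous couplings we determine exactly when this phase exists.

\begin{main}\label{T1}
Let $d\ge1$, $d<\rho<2d$, $\lambda>0$, and let $\nu$ be symmetric with a
bounded density. Then $\bar q(\beta)\le\theta^2$ for all $\beta$, and
\[
\lim_{\beta\to\infty}q(\beta)=\theta^2 .
\]
Thus there is spin glass order at all sufficiently low temperatures if
the graph percolates, and at no temperature if it does not.
\end{main}

The graph percolates exactly when $\lambda>\lambda_c$, for some
$\lambda_c\in(0,\infty)$ \cite{NS,Be}. Our second result makes no
regularity or moment assumption on the couplings.

\begin{main}\label{T2}
Let $d\ge1$, $d<\rho<2d$, and let $\nu\neq\delta_0$ be symmetric. For
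every $\varepsilon>0$ there are $K$ and $\lambda_0$ such that
$q(\beta)\ge1-\varepsilon$ whenever
\[
\lambda\ge\lambda_0,\qquad Kz^{-1/2}\le\beta\le(\log\lambda)^{-7}.
\]
\end{main}

Since $z\asymp\lambda^{d/\rho}$ for $\lambda\ge1$, this interval is
nonempty for large $\lambda$. Its left endpoint has the order of the
mean-field critical value. For $\pm1$ couplings we can also keep the
mean degree fixed and reach arbitrarily low temperatures.

\begin{main}\label{T3}
Let $d\ge1$ and $\nu=\frac12(\delta_1+\delta_{-1})$. Let $z>2$ and
$\beta_0>0$ satisfy
\begin{equation}\label{entropy}
z\,(\beta_0\tanh\beta_0-\log\cosh\beta_0)>2\log2 .
\end{equation}
\begin{itemize}
\item[(a)] If $\rho>d$ is sufficiently close to $d$, and $\lambda$ in
\eqref{kernel} is chosen so that the mean degree is $z$, then
$\inf_{\beta\ge\beta_0}q(\beta)>0$.
\item[(b)] For every $d<\rho<2d$ there is an even kernel
$p(x)\asymp|x|^{-\rho}$ with mean degree $z$ for which
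$\inf_{\beta\ge\beta_0}q(\beta)>0$.
\end{itemize}
\end{main}

\begin{remark}
For each $z>2$, condition \eqref{entropy} holds for large $\beta_0$. For
the value $z=6$ used in \cite{LPRR}, one can take $\beta_0=0.8$.
\end{remark}

\begin{remark}
The results for discrete couplings are less complete than Theorem
\ref{T1}. We do not remove the upper bound on $\beta$ in Theorem
\ref{T2}, and we do not treat $\pm1$ couplings with the kernel
\eqref{kernel} at $z=6$ for every $\rho<2d$. We make no claim about
$\rho=2d$ or about replica symmetry breaking.
\end{remark}

\subsection{Previously known results}

The diluted model descends from the fully connected chain of Kotliar,
Anderson and Stein \cite{KAS}, in which every pair interacts through a
Gaussian coupling of variance $|x-y|^{-\rho}$. The early rigorous work
on its phase diagram concerns the absence of order for $\rho>2$; see
\cite{COE}. Order for $1<\rho<2$ was proved very recently by Franz
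\cite{F}. An independent proof, in arbitrary dimension, is due to
Okuyama and Ohzeki \cite{OO}; see the accounts in \cite{F,FPR}. Franz,
Parisi and Ricci-Tersenghi \cite{FPR} then proved replica symmetry
breaking for the Gaussian chain throughout $1<\rho<2$, with or without a
Gaussian field. The proofs in \cite{F,FPR} use Gaussian interpolation
and the concavity of the free energy in the variances of the couplings.
They do not cover the diluted model. A paper on the diluted chain is
announced in \cite{FPR} as being in preparation. We know of no available
proof of spin glass order for \eqref{kernel} with any symmetric coupling
law.

For the diluted model without geometry, see Guerra and Toninelli
\cite{GT}. On Migdal--Kadanoff lattices, Pei \cite{Pe} proved order for
couplings with a bounded density. For diluted nearest-neighbor models
in $d\ge3$ with continuous couplings, the ordered phase is expected to
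extend down to the percolation threshold \cite{BBF}. Theorem \ref{T1}
establishes the long-range counterpart of that prediction.

Our main estimate is related to Talagrand's positivity principle
\cite{T,Pa}. That principle is deduced from the Ghirlanda--Guerra
identities, which are enforced by adding Gaussian interactions of all
orders to the Hamiltonian. Here the Hamiltonian cannot be changed, and
we need a rate of convergence that holds at fixed parameters.

\subsection{Ideas and techniques used in the proofs}

Suppose that a cube is divided into smaller cubes whose overlaps all
have the same sign. Then $|R|$ on the large cube is the average of $|R|$
on the small ones. Order therefore passes from one scale to the next if
the negative part of $R_AR_B$ is small for all small cubes $A,B$. Summing
losses over scales goes back to Dyson \cite{D}, and a telescoping
identity for $|R|$ on the hierarchical lattice is attributed to Pei in
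\cite[Section 2.1]{F}. Because $\rho<2d$, two cubes of side $L$ are
joined by many edges even at distance $L^{1+\gamma}$, for small
$\gamma>0$. As in long-range percolation \cite{Bi}, we can thus use
doubly exponential scales. Any negative power of $\log L$ is then a
summable loss.

The sign of $R_AR_B$ is controlled by Theorem \ref{pos}. To prove it, we
condition the random signs on one replica. This gives the signs a bias,
which is a discrete form of F\"ollmer's drift \cite{Fo}. Removing the
bias on a suitable random set of coordinates changes the free energy
very little. By convexity, the bias is then almost nonnegatively
correlated with any other replica. The size of the random set is chosen
by a pigeonhole argument, as in the pinning lemma \cite{M}. Finally, a
resampling Markov chain expresses each replica as a sum of such biases,
a vector common to all replicas, and a small error.

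Theorem \ref{pos} requires weak bonds, whereas the bonds of our model
are strong at low temperature. However, a frustrated triangle with
nearly equal strengths transmits a coupling that stays bounded as
$\beta\to\infty$. Entropic couplings of this kind are familiar in
diluted $\pm J$ models \cite{JR}. A chain of $\ell$ such triangles
transmits a coupling of size $O(2^{-\ell})$. These chains are rare, but
enough of them join $A$ to $B$.

It remains to find order at one sufficiently large scale. For continuous
couplings we use Biskup's bound on graph distances \cite{Bi}. For general
couplings we use an upper bound on the energy.

\subsection{Organization of the paper}

Section \ref{S2} fixes the notation. The positivity estimate is proved
in Section \ref{S3}, and Section \ref{S4} applies it to two cubes in the
diluted model. In Section \ref{S5} we sum over scales and prove Theorem
\ref{T1}. Theorems \ref{T2} and \ref{T3} are proved in Section \ref{S6}.

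\section{Notation}\label{S2}

We write $y_\pm=\max(\pm y,0)$ and $\tau_x=\sigma_x^1\sigma_x^2$, so that
$\av{\tau_x\tau_y}=\av{\sigma_x\sigma_y}^2$. The Euclidean norm is
$|\cdot|$ and the maximum norm is $|\cdot|_\infty$. For a random vector,
$\|f\|=(\E|f|^2)^{1/2}$. The constants $c,C>0$ may change from line to
line.

\subsection{Cubes}

Fix $0<\gamma\le(2d-\rho)/(8d)$, and note that
\begin{equation}\label{gamma}
2d-\rho-2\rho\gamma\ge4d\gamma .
\end{equation}
An \emph{$L$-cube} is a set $Lx+\{1,\dots,L\}^d$ with $x\in\Z^d$. Two
distinct $L$-cubes $A,B\subset\Lambda_N$ form an \emph{$L$-pair} if
$|x-y|_\infty\le L^{1+\gamma}$ for all $x,y\in A\cup B$. We let $\cM(L)$
be the lower limit, as $N\to\infty$, of the average of $\E\av{|R_A|}$
over the $L$-cubes $A\subset\Lambda_N$.

\subsection{Effective couplings}

A bond has weight proportional to
$1+\tanh(\beta J_{xy})\sigma_x\sigma_y$. Summing over the interior spins
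of a path multiplies these hyperbolic tangents. Summing over the apex of
a triangle with sides $J_1,J_2$ and base $J_3$ leaves a weight
proportional to $1+T\sigma_x\sigma_y$ on the base $\{x,y\}$, where
\[
T=\tanh\big(\beta J_3+\artanh(\tanh\beta J_1\tanh\beta J_2)\big).
\]
Unless \eqref{kernel} is specified, $p:\Z^d\to[0,1)$ may be any even
summable kernel with $p(0)=0$. We put $\kappa(x)=-\log(1-p(x))$.

\begin{definition}
A number $H\ge2$ is \emph{admissible} for $(p,\nu,\beta)$ if
\begin{align}
&\sum_x\kappa(x)\le H, && p(x)\ge e^{-H}|x|_\infty^{-\rho}\quad(x\ne0),
\label{adm1}\\
&\E\tanh^2(\beta J_1)\ge e^{-H}, &&
\PP\big(e^{-H}\le|T|\le\tfrac12\big)\ge e^{-H},\label{adm2}
\end{align}
where $J_1,J_2,J_3$ are independent with law $\nu$. A triangle with
$e^{-H}\le|T|\le\frac12$ is called \emph{weak}.
\end{definition}

\section{The positivity estimate for random signs}\label{S3}

Let $0<a\le1$, $0\le a_1,\dots,a_n\le a$ and $v=\sum_ia_i^2$. Let $\mu$
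be a finitely supported probability measure on $\prod_i[-a_i,a_i]$. For
$h\in\R^n$ put
\[
\Phi(h)=\log\int e^{h\cdot x}\mu(dx),\qquad
G_h(dx)=e^{h\cdot x-\Phi(h)}\mu(dx),\qquad m(h)=\nabla\Phi(h).
\]
Thus $m(h)$ is the mean of $G_h$. Let $s$ be uniform on $\{-1,1\}^n$.

\begin{theorem}\label{pos}
There is an absolute constant $C$ such that, if $v\ge2$,
\[
\E\iint(x\cdot y)_-\,G_s(dx)\,G_s(dy)\le
Cv\big(a^{1/3}+(\log v)^{-1/7}\big).
\]
\end{theorem}

No relation between $a$ and $v$ is assumed. This matters in the proof of
Theorem \ref{T2}, where $v$ can be much larger than any power of $1/a$.

We begin with some elementary facts. The function $\Phi$ is convex and
$\sqrt v$-Lipschitz. Let $\zeta$ have independent uniform signs on a set
$I$ and vanish outside $I$. By Jensen's inequality and
$\cosh y\le e^{y^2/2}$,
\begin{equation}\label{subg}
\Phi(h)\le\E\Phi(h+r\zeta)\le\Phi(h)+\frac{r^2}2\sum_{i\in I}a_i^2
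\qquad(r\in\R).
\end{equation}
For $r>0$ and $f\in\R^n$, define
\[
\psi_r(f;s)=\frac{(\Phi(s-rf)-\Phi(s))_+}{rv}.
\]
This quantity is nondecreasing in $r$. As a function of $f$ it is convex
and $v^{-1/2}$-Lipschitz. Convexity of $\Phi$ also gives, for $l\le k$,
\begin{equation}\label{psi1}
\psi_{r/k}(f_1+\dots+f_l;s)\le\sum_{j=1}^l\psi_r(f_j;s),\qquad
(f\cdot m(s))_-\le v\,\psi_r(f;s).
\end{equation}
Finally, Jensen's inequality and $e^{y_-}\le1+e^{-y}$ give
\begin{equation}\label{psi2}
\int(f\cdot y)_-\,G_s(dy)\le v\,\psi_r(f;s)+\frac{\log2}r .
\end{equation}

\begin{proof}[Proof of Theorem \ref{pos}]
Let $\varepsilon=a^{1/3}+(14/\log v)^{1/7}$. Since $|x\cdot y|\le v$, we
may assume that $\varepsilon\le\frac12$. Put
\[
k=\lceil\varepsilon^{-2}\rceil,\qquad
j_*=\lceil\varepsilon^{-6}\rceil,\qquad M=\varepsilon^{-7}.
\]
Then $a\le\varepsilon^3\le\frac18$ and
$j_*\log M\le14\varepsilon^{-7}\le\log v$. Given $s$, sample $X$ from
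$G_s$, and write $Z=(X,s)$. Let $U=(U_i)$ consist of independent uniform
variables on $[0,1]$, independent of $Z$.

\medskip\noindent\textbf{Step 1: The bias and the choice of a scale.}
For $0\le r\le1$ let
\[
w_i(r)=\E[s_i\mid\mathcal F_i(r)],\qquad
\mathcal F_i(r)=\sigma\big(X,\ (U_j,\,s_j1_{\{U_j>r\}})_{j\ne i}\big).
\]
This depends on $r$ and $U$ only through the set $\{j\ne i:U_j>r\}$, so
it is defined for all $r$ simultaneously. Let $s^{i,\pm}$ be $s$ with
its $i$th coordinate set to $\pm1$. By Bayes' formula,
\[
w_i(0)=\tanh(X_i-F_i),\qquad
F_i=\tfrac12\big(\Phi(s^{i,+})-\Phi(s^{i,-})\big).
\]
We have $|F_i|\le a_i$. Also $|F_i-m_i(s)|\le a_i^2$, because
$0\le\partial_i^2\Phi\le a_i^2$. Using $|\tanh y-y|\le|y|^3/3$ and
$w_i(r)=\E[w_i(0)\mid\mathcal F_i(r)]$, we get
\begin{equation}\label{w0}
|w_i(r)|\le2a_i,\qquad |w_i(0)-(X_i-m_i(s))|\le4a_i^2 .
\end{equation}
Each $w_i$ is a reverse martingale in $r$. Hence, for $r\le r'$,
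\[
\|w(r)-w(r')\|^2=\|w(r)\|^2-\|w(r')\|^2\le4v .
\]
Among the $j_*$ intervals $[M^j/v,M^{j+1}/v]\subset[0,1]$, $0\le j<j_*$,
there is therefore one, which we call $[u,t]$, such that
\begin{equation}\label{plateau}
\|w(r)-w(u)\|\le2\varepsilon^3\sqrt v\qquad(u\le r\le t).
\end{equation}
Note that $t=Mu$ and $tv\ge M$.

\medskip\noindent\textbf{Step 2: Removing the bias.}
Let $\bar w=t^{-1}\int_0^t\E[w(r)\mid Z]\,dr$. We claim that
\begin{equation}\label{wbar}
\E\psi_{t/3}(\bar w;s)\le C\varepsilon^3 .
\end{equation}
Put $I=\{i:U_i\le t\}$. Given $(Z,U)$, define $\tilde s$ as follows.
Outside $I$ it equals $s$. On $I$ its coordinates are independent signs
with means
\[
\frac{s_i-w_i(U_i)}{1+2a}\in[-1,1].
\]
Conditionally on $X$, $U$ and all $(s_j,\tilde s_j)$ with $U_j>U_i$, the
mean of $s_i$ is $w_i(U_i)$. Under this conditioning $\tilde s_i$ has
mean zero for $i\in I$. By revealing the coordinates in decreasing order
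of $U_i$, we see that $\tilde s_I$ is uniform given $(U,s_{I^c})$. The
same is true of $s_I$. So, given $(U,s_{I^c})$, the variables $\Phi(s)$
and $\Phi(\tilde s)$ have the same mean. By the Poincar\'e inequality on
the discrete cube, each has variance at most $\sum_{i\in I}a_i^2$. Thus
\[
\E|\Phi(\tilde s)-\Phi(s)|\le2\sqrt{tv}.
\]

Let $t'=t/(1+2a)$. Integrating over $U$ gives
$\E[\tilde s\mid Z]=(1-2at')s-t'\bar w$. The point $s-t'\bar w/2$ is the
midpoint of this vector and $(1+2at')s$. By convexity,
\[
\Phi(s-t'\bar w/2)-\Phi(s)\le
\tfrac12\E[\Phi(\tilde s)-\Phi(s)\mid Z]+at'\big(\Phi(2s)-\Phi(s)\big).
\]
Since $\Phi(h)\ge m(0)\cdot h$ for all $h$, \eqref{subg} yields
\[
\E\big(\Phi(2s)-\Phi(s)\big)_+\le
\E\big[\Phi(2s)-2m(0)\cdot s\big]+\E|m(0)\cdot s|\le3v .
\]
As $t'/2\ge t/3$, we obtain $\E\psi_{t/3}(\bar w;s)\le3(tv)^{-1/2}+6a$.
This proves \eqref{wbar}.

\medskip\noindent\textbf{Step 3: A resampling chain.}
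Let $\mathcal G=\sigma(X,U,(s_j1_{\{U_j>u\}})_j)$. Define a Markov
transition from $(X,s)$ to $(X',s')$ in three stages. Draw a fresh $U$,
draw $s'$ from the conditional law of $s$ given $\mathcal G$, and draw
$X'$ from $G_{s'}$. This preserves the law of $Z$. Let $P$ be the
transition operator, acting on vector-valued functions of $Z$, and put
\[
W=X-PX=\E\big[\,\E[X-m(s)\mid\mathcal G]\ \big|\ Z\big].
\]
If $U_i\le u$, then $\E[w_i(0)\mid\mathcal G]=w_i(u)$. If $U_i>u$, then
$\mathcal G$ also reveals $s_i$. Its likelihood given $\mathcal F_i(0)$
is $(1+s_iw_i(0))/2$, so in this case
\[
\E[w_i(0)\mid\mathcal G]=w_i(u)+
\frac{s_i\Var(w_i(0)\mid\mathcal F_i(u))}{1+s_iw_i(u)} .
\]
The last term is at most $8a_i^2$ in absolute value. With \eqref{w0},
this gives $|W-\E[w(u)\mid Z]|\le12a\sqrt v$. By \eqref{plateau},
\[
\|\bar w-\E[w(u)\mid Z]\|\le2(M^{-1}+\varepsilon^3)\sqrt v .
\]
We conclude from \eqref{wbar} that
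\begin{equation}\label{W}
\E\psi_{t/3}(W;s)\le C\varepsilon^3 .
\end{equation}

Let $Z^j=(X^j,s^j)$, $0\le j\le k$, be the stationary chain. We claim
that there is a random variable $\mathcal E\ge0$ with
$\E\mathcal E\le C\varepsilon^3tv$ such that, simultaneously for all
$f\in\R^n$, $r>0$ and $0\le i,j\le k$,
\begin{equation}\label{transfer}
\psi_{r/3}(f;s^i)\le\psi_r(f;s^j)+\frac{3\mathcal E}{rv}.
\end{equation}
Let $(s,s')$ be two consecutive sign vectors, in either order. Put
$\vartheta=k/(k+1)$ and $h=(k+1)s-ks'$, so that
$s=\vartheta s'+(1-\vartheta)h$. Define
\[
e(s,s')=\vartheta\Phi(s')+(1-\vartheta)\Phi(h)-\Phi(s)\ge0 .
\]
Since $s-\vartheta rf=\vartheta(s'-rf)+(1-\vartheta)h$, we have
\begin{equation}\label{onestep}
\psi_{\vartheta r}(f;s)\le\psi_r(f;s')+\frac{e(s,s')}{\vartheta rv}.
\end{equation}
Write $s=s^\circ+\zeta$ and $s'=s^\circ+\zeta'$, where $s^\circ$ is the
part that was not resampled. Given $(U,s^\circ)$, each of $\zeta,\zeta'$
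consists of uniform signs on $\{i:U_i\le u\}$. They need not be
independent of each other. The vector $h$ is the midpoint of
$s^\circ+2(k+1)\zeta$ and $s^\circ-2k\zeta'$. Hence \eqref{subg} gives
\[
\E\Phi(h)\le\E\Phi(s^\circ)+2(k+1)^2uv\le\E\Phi(s)+2(k+1)^2uv,
\]
and so $\E e(s,s')\le4kuv$. Let $\mathcal E$ be the sum of $e$ over the
$k$ steps, taken in both orders. Then
$\E\mathcal E\le8k^2tv/M\le C\varepsilon^3tv$. Iterating \eqref{onestep}
and using $\vartheta^k\ge\frac13$ proves \eqref{transfer}.

\medskip\noindent\textbf{Step 4: Decomposition of a replica.}
Let $\Pi$ denote conditional expectation given $s$. For any function $F$
of $Z$ we have $PF=\E[(\Pi F)(s')\mid Z]$, and therefore
\[
\|PF\|^2\le\|\Pi F\|^2=\|F\|^2-\|F-\Pi F\|^2 .
\]
Apply this to $F=P^lX$ and sum over $0\le l<k$. Since $\|X\|^2\le v$,
there is an $l<k$ for which the decomposition
\[
X=f+g+\bar x,\qquad f=X-P^lX,\quad g=P^lX-\Pi P^lX,\quad
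\bar x=\Pi P^lX
\]
satisfies $\|g\|\le\varepsilon\sqrt v$. Here $\bar x$ depends only on
$s$, and $|\bar x|\le\sqrt v$.

Take $Z^0=Z$, so that $f=\sum_{j<l}\E[W(Z^j)\mid Z^0]$. Put $r=t/(9k)$.
By \eqref{psi1}, Jensen's inequality, \eqref{transfer} and \eqref{W},
\begin{equation}\label{f}
\E\psi_r(f;s)\le\sum_{j<l}\E\psi_{t/9}(W(Z^j);s^0)
\le Ck\varepsilon^3\le C\varepsilon .
\end{equation}
Let $Y$ be a second sample of $G_s$, independent of $X$ given $s$. Since
$1/r\le9kv/M$, \eqref{psi2} and \eqref{f} give
\begin{equation}\label{fY}
\E(f\cdot Y)_-\le C\varepsilon v .
\end{equation}
Now start the chain from $(Y,s)$, independently of $X$ given $s$. Let
$\hat s^l$ be its sign vector at time $l$. Then
$\bar x=\E[m(\hat s^l)\mid X,s]$. By \eqref{psi1}, by \eqref{transfer}
for this chain, and by \eqref{f},
\begin{equation}\label{fx}
\E(f\cdot\bar x)_-\le v\,\E\psi_{r/3}(f;\hat s^l)
\le v\,\E\psi_r(f;s)+Ck\varepsilon^3v\le C\varepsilon v .
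\end{equation}
Finally, write $Y=f'+g'+\bar x$ for the same decomposition of $Y$. Then
\[
X\cdot Y=f\cdot Y+g\cdot Y+\bar x\cdot f'+\bar x\cdot g'+|\bar x|^2 .
\]
The negative parts of the first and third terms are controlled by
\eqref{fY} and \eqref{fx}. The second and fourth terms have $L^1$ norm at
most $\varepsilon v$. Hence $\E(X\cdot Y)_-\le C\varepsilon v$.
\end{proof}

\subsection{Bonds with random endpoints}

We will use Theorem \ref{pos} in the following form.

\begin{corollary}\label{bonds}
Let $\mu$ be a probability measure on $\{-1,1\}^V$, with $V$ finite. Let
$(b_i,x_i,y_i)\in[-a,a]\times V^2$ be finitely many independent random
triples, where $0<a\le1$. Assume that the law of each triple is
invariant under $b_i\mapsto-b_i$. Let $\av\cdot$ refer to
$G\propto\exp(\sum_ib_i\sigma_{x_i}\sigma_{y_i})\mu$. For fixed
$\tau\in\{-1,1\}^V$ define
\[
\Gamma(\tau)=\sum_i\E\big[b_i^2\tau_{x_i}\tau_{y_i}\big],\qquad
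v=\sum_i\E b_i^2 .
\]
If $v\ge4$, then
$\E\av{\Gamma(\sigma^1\sigma^2)_-}\le Cv(a^{1/3}+(\log v)^{-1/7})$, with
an absolute constant $C$.
\end{corollary}

\begin{proof}
Let $\hat\Gamma(\tau)=\sum_ib_i^2\tau_{x_i}\tau_{y_i}$ and
$\hat v=\sum_ib_i^2$. Given all $(|b_i|,x_i,y_i)$, we can write
$b_i=s_i|b_i|$ with $s$ uniform. On $\{\hat v\ge v/2\}$ apply Theorem
\ref{pos} to the image of $\mu$ under
$\sigma\mapsto(|b_i|\sigma_{x_i}\sigma_{y_i})_i$. The complementary event
has probability at most $4a^2/v$ by Chebyshev's inequality, and
$|\hat\Gamma|\le v/2$ on it. This proves the assertion with $\hat\Gamma$
in place of $\Gamma$.

For fixed $\tau$, the difference $\hat\Gamma-\Gamma$ is a sum of
independent centered variables bounded by $2a^2$, with total variance at
most $a^2v$. Since $e^y\le1+y+y^2$ for $|y|\le1$, we get
$\E e^{|\hat\Gamma-\Gamma|/(2a)}\le2e^{v/4}$. The relative entropy of $G$
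satisfies
\[
D(G\|\mu)=s\cdot m(s)-\Phi(s)\le\Phi(2s)-2\Phi(s),
\]
so $\E D(G\|\mu)\le2v$ by \eqref{subg}. The Gibbs variational inequality
now gives
\[
\frac{\E\av{|\hat\Gamma-\Gamma|}}{2a}\le2\,\E D(G\|\mu)+
\log\E\iint e^{|\hat\Gamma-\Gamma|/(2a)}\,d\mu\,d\mu\le5v .
\]
The error $10av$ is within the claimed bound.
\end{proof}

\section{Weak bonds in the diluted model}\label{S4}

\subsection{Frustrated triangles}

\begin{lemma}\label{triangle}
For every symmetric $\nu\neq\delta_0$, condition \eqref{adm2} holds for
all $H\ge C_\nu(1+|\log\beta|)$. For $\pm1$ couplings and
$\beta\ge\beta_0>0$, it holds for all $H\ge C(\beta_0)$.
\end{lemma}

\begin{proof}
Choose $j_0>0$ with $\PP(j_0\le|J|\le2j_0)>0$. Then
$\E\tanh^2(\beta J)\ge c\min(1,\beta^2)$. Put $u_i=\beta|J_i|$. If
$J_1J_2J_3<0$, then
\[
T=\pm\tanh\big(u_3-\phi(u_1,u_2)\big),\qquad
\phi(u_1,u_2)=\artanh(\tanh u_1\tanh u_2).
\]
The function $\phi$ is increasing and $1$-Lipschitz in each variable.
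Moreover,
\[
b(u):=u-\phi(u,u)=\tfrac12\log\frac2{1+e^{-4u}}
\]
increases from $0$ to $\frac12\log2$. Let
$\delta=b(\beta j_0)/4\ge c\min(1,\beta)$. Covering
$[\beta j_0,2\beta j_0]$ by intervals of length $\delta$, we find
$u\ge\beta j_0$ with
$\PP(u\le\beta|J|\le u+\delta)\ge c\min(1,\beta^{-1})$. If all three
$u_i$ lie in this interval, then
\[
2\delta\le b(u)-2\delta\le u_3-\phi(u_1,u_2)\le b(u)+\delta<\tfrac12 .
\]
Thus $\tanh(2\delta)\le|T|\le\frac12$ with probability at least
$c\min(1,\beta^{-3})$. This proves the first claim.

For $\pm1$ couplings, put $\vartheta=\tanh\beta$. With probability
$\frac12$ we have
$|T|=\vartheta/(1+\vartheta+\vartheta^2)\in[\vartheta/3,1/3]$, and the
second claim follows.
\end{proof}

\subsection{Chains between two cubes}

\begin{proposition}\label{chain}
Let $H$ be admissible and $L\ge2$. For every $N$ and every $L$-pair
$A,B\subset\Lambda_N$,
\[
\E\av{(R_AR_B)_-}\le C(d,\gamma)\Big(\frac H{\log L}\Big)^{1/7}.
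\]
\end{proposition}

\begin{proof}
We may assume that $\omega=(\log L)/H$ is large. Below, $o(1)$ refers to
$\omega\to\infty$ and is uniform in everything except $d$ and $\gamma$.
Put $\ell=\lceil\log_2\omega\rceil$ and $r=\lfloor L^\gamma\rfloor$. Note
that $e^{H\ell}=L^{\ell/\omega}=L^{o(1)}$.

\medskip\noindent\textbf{Step 1: Candidate chains.}
Place $\lfloor L/r\rfloor^d$ disjoint cubes of side $r$ in $A$, and call
them \emph{cells}. In each cell fix $\lfloor\sqrt r\rfloor$ disjoint
\emph{segments}, each made of $2\ell+1$ consecutive sites on a
coordinate line. The rest of the cell is its \emph{core}. All cores have
the same size.

Let $S=\{z_0,\dots,z_{2\ell}\}$ be a segment in a cell with core $D$. We
divide the pairs of sites of $\Lambda_N$ that meet $S$ into three
classes:
\begin{itemize}
\item \emph{internal pairs}, which are the sides of the triangles
$\{z_{2j},z_{2j+1},z_{2j+2}\}$, $0\le j<\ell$;
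\item \emph{ports}, which are the pairs $\{z_0,x\}$ with $x\in D$ and
$\{z_{2\ell},y\}$ with $y\in B$;
\item \emph{forbidden pairs}, which are all the others.
\end{itemize}
An internal pair or port of $S$ meets no other segment. Let $\xi_S$
record the edges and couplings on the internal pairs and ports of $S$.
The $\xi_S$ are independent of each other and of all forbidden pairs.

Put $\pi=|D||B|r^{-\rho}L^{-\rho(1+\gamma)}\le1$, and define a law $Q_S$
for $\xi_S$ as follows. All internal pairs are edges, and the $\ell$
triangles have independent couplings conditioned to be weak. With
probability $1-\pi$, no port is an edge. With probability $\pi$, exactly
two ports $\{z_0,x\}$ and $\{z_{2\ell},y\}$ are edges, where $(x,y)$ is
uniform on $D\times B$. Their couplings are independent with law $\nu$.

We compare the true law of $\xi_S$ with $Q_S$. By \eqref{adm1} and
\eqref{adm2}, each triangle is present and weak with probability at
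least $e^{-4H}4^{-3d}$. No port is an edge with probability at least
$e^{-2H}$. Two prescribed ports as above, and no others, are edges with
probability at least $e^{-4H}r^{-\rho}L^{-\rho(1+\gamma)}$. Hence, as
measures,
\[
\operatorname{Law}(\xi_S)\ge\alpha Q_S,\qquad
\alpha=e^{-4H(\ell+1)}4^{-3d\ell}=L^{-o(1)} .
\]
We may therefore generate $\xi_S$ by first \emph{marking} $S$ with
probability $\alpha$. We sample from $Q_S$ if $S$ is marked, and from
the normalized remainder otherwise.

\medskip\noindent\textbf{Step 2: Most cells contain a chain.}
Call $S$ \emph{good} if it is marked and none of its forbidden pairs is
an edge. This has probability
$P_S\ge\alpha e^{-(2\ell+1)H}=L^{-o(1)}$. Two distinct segments are both
good with probability $P_SP_{S'}e^{\kappa(S,S')}$, where
$\kappa(S,S')=\sum_{x\in S,\,y\in S'}\kappa(x-y)$. By \eqref{adm1},
\[
1+\sum_{S'\ne S}\big(e^{\kappa(S,S')}-1\big)\le e^{(2\ell+1)H}.
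\]
So the number $\mathcal N$ of good segments in a cell satisfies
$\Var\mathcal N\le e^{(2\ell+1)H}\,\E\mathcal N$. Chebyshev's inequality
gives $\PP(\mathcal N=0)\le L^{-\gamma/2+o(1)}$.

In each cell with $\mathcal N>0$, select the first good segment in some
fixed order. Let $A'$ be the union of the cores of these cells. The
sites outside the cells and the sites in segments make up a fraction at
most $L^{-\gamma/2+o(1)}$ of $A$. Thus, for large $\omega$,
\begin{equation}\label{Aprime}
\E|A\setminus A'|\le L^{-\gamma/3}|A| .
\end{equation}

\medskip\noindent\textbf{Step 3: Summing over the spins of the chains.}
Condition on all marks and on all of the disorder except the $\xi_S$ of
the selected segments. The selection depends only on the marks and the
forbidden pairs. Hence these $\xi_S$ remain independent, with laws
$Q_S$. Let $\mu$ be the Gibbs measure of the system with the selected
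segments deleted. It is fixed by the conditioning.

Summing over the spins of a selected segment multiplies $\mu$ by a
constant times $e^{b\sigma_x\sigma_y}$. Here $b=0$ if no port is an edge.
Otherwise
\[
\tanh b=\tanh(\beta J)\tanh(\beta J')\,T_1\cdots T_\ell ,
\]
where $J,J'$ are the couplings of the two ports and $T_j$ comes from the
$j$th triangle. The variable $b$ is symmetric, and
$|b|\le2^{1-\ell}\le2/\omega$. We can take $(x,y)$ to be uniform on
$D\times B$ and independent of $b$, also when $b=0$. The second moment
$v_0$ of $b$ is the same in all cells, and $v_0\ge\pi e^{-2H(\ell+1)}$.

We are now in the setting of Corollary \ref{bonds}, with $a=2/\omega$ and
\[
\Gamma(\tau)=vR_{A'}R_B,\qquad v=v_0|A'|/|D| .
\]
If $|A'|\ge|A|/2$, then $v\ge L^{2d-\rho-2\rho\gamma-o(1)}\ge L^\gamma$
by \eqref{gamma}. We also have $|R_A-R_{A'}|\le2|A\setminus A'|/|A|$.
Using \eqref{Aprime} for this error and for the event $|A'|<|A|/2$, we
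obtain
\[
\E\av{(R_AR_B)_-}\le
C\big(\omega^{-1/3}+(\gamma\log L)^{-1/7}+L^{-\gamma/3}\big)
\le C\omega^{-1/7}. \qedhere
\]
\end{proof}

\subsection{Single edges}

When $\lambda$ is large, chains appear only at scales exponentially
large in $\lambda$. At smaller scales we use the edges themselves, which
are weak if $\beta$ is small.

\begin{proposition}\label{edges}
Let $p$ be given by \eqref{kernel} with $\lambda\ge1$. Let
$\beta\ge\lambda^{-1/2}$ and $L\ge\max(2,\lambda^{1/\rho})$. For every
$L$-pair,
\[
\E\av{(R_AR_B)_-}\le C(d,\gamma,\nu)
\big(\beta^{1/3}+(\log L)^{-1/7}+zL^{-d}\big).
\]
\end{proposition}

\begin{proof}
Choose $j_0>0$ with $\nu_0=\PP(j_0\le|J|\le2j_0)>0$. We may assume that
$a=2j_0\beta\le1$ and that $L$ is large. Put
$\eta=\nu_0\lambda(\sqrt d\,L^{1+\gamma})^{-\rho}\le1$. For
$(x,y)\in A\times B$ and $p=p(x-y)$ we have $\eta\le\nu_0p/(1-p)$. If
$\{x,y\}$ is an edge with $j_0\le|J_{xy}|\le2j_0$, mark it independently
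with probability $\eta(1-p)/(\nu_0p)$.

Call a pair in $A\times B$ \emph{free} if it is a non-edge or a marked
edge. Condition on the set $F$ of free pairs and on the disorder outside
$F$. The free pairs then carry independent, identically distributed
symmetric bonds of size at most $a$. Each is nonzero with probability
$\eta/(1+\eta)$. In Corollary \ref{bonds}, $\Gamma/v$ is therefore the
average of $\tau_x\tau_y$ over $F$. It differs from $R_AR_B$ by at most
twice the fraction of pairs that are not free. Such pairs are edges, so
this fraction has mean at most $zL^{-d}$. When it is at most $\frac12$,
\[
v\ge c\lambda\beta^2L^{2d-\rho-\rho\gamma}\ge cL^\gamma .
\]
The claim follows from Corollary \ref{bonds}.
\end{proof}

\section{An application to continuous couplings}\label{S5}

\subsection{Summing over scales}

Given an integer $L_0$, put $L_{j+1}=L_j\lceil L_j^{\gamma/4}\rceil$. If
$L_0$ is larger than a constant depending on $\gamma$, then
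\begin{equation}\label{scales}
\log L_j\ge(1+\gamma/4)^j\log L_0,\qquad L_{j+2}\le L_j^{1+\gamma}.
\end{equation}

\begin{proposition}\label{sum}
Assume \eqref{scales}. If $\E\av{(R_AR_B)_-}\le\delta_j$ for all $N$ and
all $L_j$-pairs, then
\[
\sqrt{q(\beta)}\ge\cM(L_0)-\sum_{j\ge0}\sqrt{2\delta_j}.
\]
Consequently, if $H$ is admissible, then for every $L\ge2$,
\begin{equation}\label{criterion}
\sqrt{q(\beta)}\ge\cM(L)-C(d,\gamma)\Big(\frac H{\log L}\Big)^{1/14}.
\end{equation}
\end{proposition}

\begin{proof}
Let $V\subset\Lambda_N$ be a union of $n$ distinct $L_j$-cubes $A_i$, of
diameter at most $L_j^{1+\gamma}$ in the maximum norm. Then
\[
\Big(\frac1n\sum_i|R_{A_i}|\Big)^2-R_V^2
=\frac2{n^2}\sum_{i\ne i'}(R_{A_i}R_{A_{i'}})_- .
\]
Since $y-y'\le(y^2-y'^2)^{1/2}$ for $y\ge y'\ge0$, it follows that
\begin{equation}\label{step}
\E\av{|R_V|}\ge\frac1n\sum_i\E\av{|R_{A_i}|}-\sqrt{2\delta_j}.
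\end{equation}
For large $N$, choose $k$ with $L_{k+1}\le N<L_{k+2}$. Let $\Lambda'$ be
the union of the $L_k$-cubes in $\Lambda_N$. Apply \eqref{step} to
$\Lambda'$ with $j=k$. Then apply it to every $L_{j+1}$-cube in
$\Lambda'$, for $j=k-1,\dots,0$. The fraction of $\Lambda_N$ outside
$\Lambda'$ is at most $dL_k/L_{k+1}$, which tends to zero. As
$\E\av{R^2}\ge(\E\av{|R|})^2$, the first claim follows.

For \eqref{criterion}, take $L_0=L$ and use Proposition \ref{chain} and
\eqref{scales}. If $L$ is too small for \eqref{scales}, the bound holds
trivially with a large enough constant.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}

We use two known facts about the graph \eqref{kernel} when $\theta>0$.
First, there is almost surely exactly one infinite cluster $\mathcal C$
\cite{AKN}. Second, let $\operatorname{dist}$ be the graph distance and
let $\Delta=\log2/\log(2d/\rho)$. By \cite[Theorem 1.1]{Bi},
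\begin{equation}\label{biskup}
\lim_{|x|\to\infty}\PP\big(0,x\in\mathcal C,\
\operatorname{dist}(0,x)>(\log|x|)^{\Delta+1}\big)=0 .
\end{equation}
If $\theta=0$, put $\mathcal C=\emptyset$. Write
$\theta_A=|\mathcal C\cap A|/|A|$. By the ergodic theorem,
$\theta_A\to\theta$ in $L^2$ as the side of the cube $A$ grows.

The correlation $\av{\sigma_x\sigma_y}$ vanishes if $x$ and $y$ lie in
different clusters. The expected fraction of pairs in $\Lambda_N$ that
lie in a common finite cluster tends to zero. Hence
$\bar q(\beta)\le\lim_N\E\theta_{\Lambda_N}^2=\theta^2$.

For the lower bound assume that $\theta>0$. Let $C_\nu$ bound the density
of $\nu$. For an edge $\{x,y\}\subset\Lambda_N$ we have
$\av{\sigma_x\sigma_y}=\tanh(\beta J_{xy}+h)$, where $h$ does not depend
on $J_{xy}$. Integrating over $J_{xy}$ gives
\[
\E\big[\av{1_{\{\tau_x\ne\tau_y\}}}\mid\text{graph}\big]
=\tfrac12\E\big[\cosh^{-2}(\beta J_{xy}+h)\mid\text{graph}\big]
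\le C_\nu/\beta .
\]
So if $x$ and $y$ are joined in $\Lambda_N$ by a path of at most
$\sqrt\beta$ edges, a union bound yields
\begin{equation}\label{path}
\E[\av{\tau_x\tau_y}\mid\text{graph}]\ge1-2C_\nu\beta^{-1/2}.
\end{equation}

Take $L=\lceil\exp((\log\beta)^2)\rceil$, and let $o(1)$ refer to
$\beta\to\infty$. For an $L$-cube $A\subset\Lambda_N$,
\begin{equation}\label{cluster}
\theta_A\av{|R_A|}\ge\frac1{|A|}\sum_{x\in\mathcal C\cap A}\av{\tau_xR_A}
=\frac1{|A|^2}\sum_{x,y\in\mathcal C\cap A}\av{\tau_x\tau_y}.
\end{equation}
For large $\beta$ we have $(\log(\sqrt dL))^{\Delta+1}\le\sqrt\beta$. By
\eqref{biskup}, the expected number of pairs in the last sum with
$\operatorname{dist}(x,y)>\sqrt\beta$ is $o(|A|^2)$. At fixed $\beta$,
the probability that all other pairs have a shortest path inside
$\Lambda_N$ tends to one as the distance from $A$ to the complement of
$\Lambda_N$ grows. We average \eqref{cluster} over the disorder and over
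$A$, use \eqref{path}, and let $N\to\infty$. This gives
$\theta\cM(L)\ge\theta^2-o(1)$.

By Lemma \ref{triangle}, $H=C\log\beta$ is admissible for large $\beta$.
Since $H/\log L\to0$, \eqref{criterion} gives
$\sqrt{q(\beta)}\ge\theta-o(1)$. \qed

\subsection{Infinite-volume Gibbs measures}

The graph is almost surely locally finite, so Gibbs measures on $\Z^d$
are defined by the usual DLR equations. The next statement applies in
the setting of each of the three theorems.

\begin{proposition}\label{gibbs}
If $\bar q(\beta)>0$, then almost surely there is a Gibbs measure under
which some spin has nonzero mean. In particular, the Gibbs measure is
not unique.
\end{proposition}

\begin{proof}
Let $\mathfrak m_x^{(n)}$ be the largest absolute value of the mean of
$\sigma_x$ in the box of radius $n$ around $x$, over all boundary
conditions. It decreases to a limit $\mathfrak m_x$. By compactness, this
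limit is attained by a Gibbs measure. Suppose that the box and its
neighbors in the graph lie in $\Lambda_N$, and that $y\in\Lambda_N$ is
outside the box. Then $|\av{\sigma_x\sigma_y}|\le\mathfrak m_x^{(n)}$.
Averaging over $x,y$ and letting first $N$ and then $n$ tend to
infinity, we get $\bar q(\beta)\le\E\mathfrak m_0^2$. By ergodicity,
almost surely $\mathfrak m_x>0$ for some $x$. Flipping all spins gives a
second Gibbs measure.
\end{proof}

\section{General symmetric couplings}\label{S6}

\subsection{An energy bound}

When $\nu$ has atoms, \eqref{path} is not available. We replace it by the
following first moment estimate. Put $\bar t=\E|\tanh\beta J|$.

\begin{lemma}\label{energy}
For every $u>0$,
\begin{multline*}
\limsup_{N\to\infty}\frac1{z|\Lambda_N|}\sum_{x,y\in\Lambda_N}
p(x-y)\big(1-\E\av{\tau_x\tau_y}\big)\\
\le\frac{2z^{-1}\log2+\log\cosh u}{u\bar t}+4\bar t\max_xp(x).
\end{multline*}
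\end{lemma}

\begin{proof}
For a pair $e=\{x,y\}\subset\Lambda_N$ write $p_e=p(x-y)$ and
$\sigma_e=\sigma_x\sigma_y$. Let $\epsilon_e$ be the sign of $J_e$, taken
to be zero if $e$ is not an edge. Let $c_e$ be the Gibbs mean of
$\sigma_e$ with $e$ deleted. It is independent of the disorder on $e$.
If $e$ is an edge and $t=|\tanh\beta J_e|$, then
\[
\av{\sigma_e}=\frac{c_e+\epsilon_et}{1+\epsilon_etc_e}.
\]
Thus $|\av{\sigma_e}-c_e|\le2t$. The average of
$\epsilon_e\av{\sigma_e}$ over the sign of $J_e$ is
$t(1-c_e^2)/(1-t^2c_e^2)$. Therefore
\[
\E\av{\sigma_e}^2\ge\E c_e^2-4\bar tp_e,\qquad
\E[\epsilon_e\av{\sigma_e}]\ge\bar tp_e(1-\E c_e^2).
\]
On the other hand, Jensen's inequality at fixed graph gives
\[
u\sum_e\E[\epsilon_e\av{\sigma_e}]\le
\E\log\sum_\sigma e^{u\sum_e\epsilon_e\sigma_e}
\le|\Lambda_N|\log2+\sum_ep_e\log\cosh u .
\]
Combine these bounds and use $|\Lambda_N|^{-1}\sum_ep_e\to z/2$.
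\end{proof}

\subsection{Proof of Theorem \ref{T2}}

Here constants depend on $d,\rho,\nu$. The symbol $o(1)$ refers to
$\lambda\to\infty$, uniformly over the stated range of $\beta$. In this
range, $c\beta\le\bar t=o(1)$. Take $u=z^{-1/2}$ and use
$\log\cosh u\le u^2/2$. The right-hand side in Lemma \ref{energy} is then
at most $C/K+o(1)$.

Let $L_0=\lceil b\lambda^{1/\rho}\rceil$, where $b\ge1$ is fixed.
Distinct sites of an $L_0$-cube satisfy $p(x-y)\ge cb^{-\rho}$. Also
$zL_0^{-d}\le Cb^{-d}$. All terms of the sum in Lemma \ref{energy} are
nonnegative, so we may keep only the pairs in a common $L_0$-cube. Since
$|R_A|\ge R_A^2$, we obtain
\[
\cM(L_0)\ge1-Cb^{\rho-d}K^{-1}-o(1).
\]

We now apply the first part of Proposition \ref{sum}. By \eqref{scales},
at most $C\log\lambda$ scales satisfy $\log L_j<\lambda^2$. For these we
use Proposition \ref{edges}, which applies because
$\beta\ge\lambda^{-1/2}$ for large $\lambda$. Their total contribution is
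at most
\[
C\big(\beta^{1/6}\log\lambda+(\log L_0)^{-1/14}+b^{-d/2}\big)
\le Cb^{-d/2}+o(1).
\]
For the remaining scales we use Proposition \ref{chain}. By Lemma
\ref{triangle}, $H=C\lambda$ is admissible, so these scales contribute at
most $C\lambda^{-1/14}$. Altogether,
\[
\sqrt{q(\beta)}\ge1-Cb^{\rho-d}K^{-1}-Cb^{-d/2}-o(1).
\]
The theorem follows by choosing $b$, then $K$, and then $\lambda_0$
large. \qed

\subsection{Proof of Theorem \ref{T3}}

By \eqref{entropy}, we can define $c_0>0$ by
\[
\frac{2z^{-1}\log2+\log\cosh\beta_0}{\beta_0\tanh\beta_0}=1-4c_0 .
\]
Let $\beta\ge\beta_0$, and suppose that $\max_xp(x)\le c_0/4$. Put
$f(x)=z^{-1}\sum_{y\in\Lambda_N}p(x-y)\tau_y$. Lemma \ref{energy} with
$u=\beta_0$ gives
\[
\liminf_{N\to\infty}\frac1{|\Lambda_N|}\sum_{x\in\Lambda_N}
\E\av{\tau_xf(x)}\ge3c_0 .
\]
We have $|f|\le1$. On an $L$-cube $A$, the oscillation of $f$ is at most
\[
\osc(L):=z^{-1}\max_{|h|_\infty<L}\sum_x|p(x+h)-p(x)| .
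\]
Hence $\sum_{x\in A}\tau_xf(x)\le|A|(|R_A|+\osc(L))$, and so
$\cM(L)\ge3c_0-\osc(L)$. By \eqref{criterion}, we have
$q(\beta)\ge c_0^2$ as soon as, for some $L$ and some admissible $H$,
\begin{equation}\label{three}
\max_xp(x)\le\frac{c_0}4,\qquad\osc(L)\le c_0,\qquad
C(d,\gamma)\Big(\frac H{\log L}\Big)^{1/14}\le c_0 .
\end{equation}
By Lemma \ref{triangle}, $H$ can be chosen independently of
$\beta\ge\beta_0$.

\medskip\noindent\textbf{Part (a).}
For $\rho\le3d/2$ we can fix $\gamma=1/16$. As $\rho\downarrow d$ with
$z$ fixed, we have $\lambda\to0$ and eventually $\sum_x\kappa(x)\le2z$.
Thus $H=C\log(1/\lambda)$ is admissible. Splitting the sum at
$|x|=2|h|$, we find for $h\neq0$ that
\begin{align*}
\sum_x|p(x+h)-p(x)|&\le2\lambda\sum_{0<|x|\le3|h|}|x|^{-d}
+C\lambda|h|\sum_{|x|>2|h|}|x|^{-d-1}\\
&\le C\lambda\log(2+|h|).
\end{align*}
With $L=\lceil\exp(\lambda^{-1/2})\rceil$, all three left-hand sides in
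\eqref{three} tend to zero as $\rho\downarrow d$.

\medskip\noindent\textbf{Part (b).}
Fix $\delta>0$ with $\delta\sum_{x\ne0}|x|^{-\rho}\le c_0/8$. For a large
integer $n$ put
\[
p(x)=\delta|x|^{-\rho}+\alpha_n1_{\{|x|_\infty\le n\}}\qquad(x\ne0),
\]
where $\alpha_n=O(n^{-d})$ is chosen so that the mean degree is $z$.
There is an admissible $H$ that does not depend on $n$. With
$L=\lceil\sqrt n\,\rceil$ we have $\osc(L)\le c_0/2+CL/n$. Hence
\eqref{three} holds for large $n$. \qed

\end{document}
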